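\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\fm}{\mathfrak m}

\begin{document}
\title[Lower bounds for the Mabuchi energy]{Lower boundedness of the Mabuchi energy is not an algebraic condition}
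\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C55, 32Q26}
\keywords{Mabuchi energy, CM stability, K-stability, conjugate varieties, small divisors.}

\begin{abstract}
We consider the following problem: find a condition on the algebraic geometry of a polarized manifold $(X,L)$ which holds exactly when the Mabuchi energy is bounded below on the K\"ahler metrics in $c_1(L)$.

Such conditions are known for Fano manifolds, for each space of Bergman metrics, and for properness in place of a lower bound. We prove that in general there is none. We construct a smooth polarized family $(X_t,L_t)$, defined over $\Q$, whose Mabuchi energy is bounded below for every Diophantine $t$ on the unit circle and unbounded below for a dense $G_\delta$ set of $t$ on the unit circle. Consequently an automorphism of the field $\C$ can carry a polarized manifold with a lower bound to one without.
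\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(X,L)$ be a polarized manifold and let $\om\in c_1(L)$ be a K\"ahler form. Write $\nu_\om$ for the Mabuchi energy on the space $\cH_\om$ of K\"ahler potentials, and $\mathcal B_k\subset\cH_\om$ for the Bergman metrics of level $k$. The program of Yau, Tian and Donaldson asks for algebro-geometric conditions equivalent to each of the following:
\begin{align}\label{problems}
\begin{split}
i)&\quad \nu_\om\ \text{is proper on $\cH_\om$ modulo automorphisms},\\
ii)&\quad \nu_\om\ \text{is bounded below on $\mathcal B_k$, for a given $k$},\\
iii)&\quad \nu_\om\ \text{is bounded below on $\cH_\om$}.
\end{split}
\end{align}
In each case one has to find the condition as well as prove the equivalence.

Two of these problems are solved. Property $i)$ amounts to the existence of a constant scalar curvature K\"ahler (cscK) metric \cite{CC}. It was characterized algebraically by Boucksom--Jonsson \cite{BJ} and Darvas--Zhang \cite{DZ}, and Trusiani \cite{Tru} identified it with uniform K-stability relative to the automorphism group. Property $ii)$ was characterized by Paul \cite{P1,P2}. In this article we show that the third problem has no solution.

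\subsection{Semistability and lower bounds}
We first recall what is known. Let $R$ and $\Delta$ be the resultant and the hyperdiscriminant of $X$ in the embedding given by $L^k$. Paul calls the embedding \emph{CM semistable} if the orbit closures $\overline{\mathcal O}_{R\Delta}$ and $\overline{\mathcal O}_R$ are disjoint, and he proves that this is equivalent to $ii)$. Dervan and Reboulet \cite{DeR} gave a numerical criterion in terms of arcs. In \cite{P2} Paul proposed to reach $iii)$ by letting $k\to\infty$. He later proved \cite{P3} that $iii)$ is equivalent to \emph{asymptotic semistability}, a uniform lower bound for the suitably normalized distances between these orbit closures. That condition involves the absolute value of $\C$, through Mahler measures. The question is whether the absolute value can be eliminated.

For Fano manifolds with $L=-K_X$ it can: Li \cite{Li} proved that $iii)$ is equivalent to K-semistability. For general polarizations K-semistability is not enough. After Liu's counterexample \cite{Liu} to the original Yau--Tian--Donaldson conjecture, Tian and Zhang \cite{TZ} found a K-semistable toric surface whose Mabuchi energy decreases logarithmically along a ray. Their example excludes one candidate for the condition. It leaves room for a finer one, for instance a condition which also sees the logarithmic term. To exclude all candidates we use a feature they must share.

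\begin{definition}
A property of polarized manifolds is \textbf{\emph{algebraic}} if it is preserved when an automorphism of the field $\C$ is applied to the equations of $(X,L)$.
\end{definition}

Any condition expressed through test configurations, filtrations, valuations, arcs, intersection numbers or Zariski closures of orbits is algebraic in this sense. Thus $i)$ and $ii)$ are algebraic. Our main result is the following.

\begin{theorem}\label{main}
In every sufficiently large dimension there are two polarized manifolds, conjugate under an automorphism of $\C$, such that the Mabuchi energy of the first is bounded below and that of the second is not.
\end{theorem}

It follows from a statement about a single family. Let $J$ denote Aubin's functional.

\begin{theorem}\label{family}
For every sufficiently large $n$ there is a smooth projective family $(X_t,L_t)$ of polarized $n$-folds over a nonempty open subset of $\mathbb A^1_\Q$ with the following properties.
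\begin{enumerate}
\item Suppose that $|t|=1$ and that $|t^j-1|\ge e^{-Cj}$ for some $C$ and all $j\ge1$. Then the Mabuchi energy of $(X_t,L_t)$ is bounded below.
\item Let $f\ge0$ be a continuous function on $[0,\infty)$ with $f(r)=o(r)$. Then for all $t$ in a dense $G_\delta$ subset of the unit circle, $\nu_\om+f(J)$ is unbounded below on the K\"ahler potentials of $(X_t,L_t)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item Paul's asymptotic semistability is not algebraic.
\item The locus in a family where the Mabuchi energy is bounded below need not belong to the $\sigma$-algebra generated by the Zariski closed sets.
\item For every $f$ as above there is a K-semistable polarized manifold, CM semistable for every very ample power of $L$, on which $\nu_\om+f(J)$ is unbounded below.
\end{enumerate}
\end{corollary}

\begin{remark}
The dimension of our examples is large and we have not estimated it. Their automorphism groups contain a torus of rank five. The two manifolds in Theorem \ref{main} correspond to transcendental values of $t$.
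\end{remark}

Here is an informal account of the mechanism. We blow up $N$ points $(t^j,1)$ of a two-dimensional torus with coordinates $\zeta_1,\zeta_2$, lying in a stratum of a toric manifold. An auxiliary moment coordinate $s$ controls the size $m\sim s$ of the blow-up. We arrange that for each small $s>0$ the degeneration of the torus in the direction $(s,1)$ costs almost no energy. The blow-up lowers this cost, by an amount proportional to the width of the thinnest strip of monomials which can vanish to order $m$ at the $N$ points. For general $t$ this width is $O(\sqrt N\,ms)$. If $s=1/q$ and $t^q=1$, all the points lie on the curve $\zeta_2=\zeta_1^q$ and the width jumps to about $Nms$. We place the cost between the two. Every root of unity of large order is then unstable, and the numbers $t^q-1$ enter the lower bound as small divisors.

We use Donaldson's description of the toric Mabuchi energy \cite{Don}, and the idea of prescribing a scalar curvature problem by fibering over a product of curves \cite{ACGT,AJL,Liu}. Related phenomena are known for line bundles: nefness of an $\R$-divisor can fail on a countable dense union of subvarieties \cite{Les}, and Diophantine conditions can imply semipositivity \cite{Bru}.

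\subsection{Organization}
In Section \ref{basic} we construct the family, leaving one weight function free, and express its Mabuchi energy through energies on surfaces. In Section \ref{convex} we choose the weight and prove an inequality for convex functions (Proposition \ref{toric}). Section \ref{lower} proves the lower bound. Section \ref{roots} treats roots of unity and completes the proofs.

\section{The Basic Construction and Further Results}\label{basic}

We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. A potential $\vp$ is a plurisubharmonic (psh) weight on a line bundle, $\om_\vp$ is its curvature, and $\MA(\vp)=\om_\vp^n/n!$. The support function of a convex body $P$ is $h_P$, and $u^*$ is the Legendre transform of $u$. We use the following results on compact K\"ahler manifolds.

\begin{itemize}
\item[(F1)] In a K\"ahler class, the psh envelope of a minimum of finitely many smooth weights has bounded Laplacian \cite{DR}. Its Monge--Amp\`ere measure vanishes off the contact set, and agrees with that of a weight on the set where it touches this weight.
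\item[(F2)] If $\vp\le\psi+O(1)$, the non-pluripolar mass of $\vp$ is at most that of $\psi$ \cite{WN}. If the psh envelope $\chi$ of $\min(\vp,\psi)$ is not $-\infty$, then $\MA(\chi)\le1_{\{\chi=\vp\}}\MA(\vp)+1_{\{\chi=\psi\}}\MA(\psi)$ \cite{DDL}.
\item[(F3)] Chen's formula \cite{Chen} extends $\nu_\om$ to bounded potentials. Each such potential of finite entropy is a limit of smooth K\"ahler potentials along which $\nu_\om$ and $J$ converge \cite{BDL}.
\item[(F4)] Two continuous weights on an ample line bundle $L$ define sup norms on $H^0(kL)$. The logarithm of the ratio of the volumes of their unit balls, divided by $k^{n+1}$, tends to the difference of the Monge--Amp\`ere energies of their psh envelopes \cite{BB}.
\end{itemize}

Let $N$ be the fourth power of a large even integer. We then choose positive rational numbers
\begin{equation}\label{order}
c,\quad\delta,\quad h,\quad\beta,\quad\eta,\quad\kappa,\quad\gamma,\quad\eta'
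\end{equation}
\emph{in this order}, each sufficiently small in terms of $N$ and its predecessors. We require $1/h$, $1/\beta$ and $1/\gamma$ to be integers. None of these choices depends on $t$.

\subsection{The fiber}
Let $\Gamma=[0,1]^4$ and $\hG=\Gamma\times[-\frac12,\frac12]$, with coordinates $x=(z,s)$, $z=(z_1,\dots,z_4)$. For $x\in\hG$ let $P_x\subset\R^2$ be the rectangle
\begin{align}\label{rectangle}
\begin{split}
-\tfrac12+\beta(c-z_3)_+&\le y_1\le\tfrac12-\beta\max(0,\ z_3-1+c,\ -\gamma s),\\
-\tfrac12+\beta(c-z_4)_+&\le y_2\le\tfrac12-\beta(z_4-1+c)_+.
\end{split}
\end{align}
Let $\Pi=\{(x,y):y\in P_x\}$. We denote its slices by $\Pi_s$ and its halves $\{\pm s\ge0\}$ by $\Pi^\pm$. Put $z_0=\gamma(\frac12-s)$. In the lattice coordinates $z_0,\dots,z_4,y_1/\beta,y_2/\beta$, the polytope $\Pi$ is obtained from a box by successive standard truncations of faces of codimension two. So it is Delzant, and it defines a toric sevenfold $V$ with an ample $\Q$-line bundle.

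Let $w_0,\dots,w_4,\tilde\zeta_1,\tilde\zeta_2$ be the coordinates on the dense torus, and put
\[
\zeta_i=\tilde\zeta_i^{1/\beta},\qquad\sigma_i=\log|w_i|^2,\qquad\rho_i=\log|\zeta_i|^2,\qquad\xi=(\sigma,\rho).
\]
We write $\langle x,\sigma\rangle=\sum_0^4z_i\sigma_i$. Suppose that $t\ne0$ and $t^j\ne1$ for $0<j<N$, and set
\[
Z=\{(t^j,1):1\le j\le N\}\subset(\C^*)^2.
\]
Let $Y$ be the blow-up of $V$ at the points $\{w=0,\ \zeta\in Z\}$. We polarize it by subtracting $\gamma/2$ times the exceptional divisor. This class is ample. Indeed
\[
\tfrac{3\gamma}4\log\Big(\sum|w_i|^2+|\zeta_2-1|^2+\prod|\zeta_1-t^j|^2\Big)
\]
has Newton polytope in $\Pi$ and isolated poles at our points, so their Seshadri constant is at least $3\gamma/4$.

All potentials on $V$ and $Y$ will be invariant under rotations of the $w_i$ and under the deck group of $\tilde\zeta\mapsto\zeta$. We regard them as functions of $(\sigma,\zeta)$. The moment map of the rotations is $x=\nabla_\sigma\vp\in\hG$.

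\subsection{The base}
Let $a_i$ be finitely many positive rational affine functions on $\hG$ with integer slopes in $z_0,\dots,z_4$. Let $C_i$ be curves over $\Q$, each with a rational point. Take five line bundles on $\prod C_i$ whose degrees on $C_i$ are the slopes of $a_i$, and let $X_t$ be the associated bundle with fiber $Y$. This is a semisimple principal fibration in the sense of \cite{AJL}. It has a $\Q$-polarization for which $C_i$ has area $a_i(x)$ at moment level $x$. A fixed multiple of it is $L_t$. The family is defined over $\Q$. Each potential $\vp$ on $Y$ induces a \emph{compatible} potential on $X_t$, whose volume form is $\prod a_i(x)$ times the product of $\MA(\vp)$ and a fixed volume form on the base.

The curves enter the Mabuchi energy through $\prod a_i$ and $\sum(2-2g(C_i))/a_i$. We now show how to prescribe the second function.

Let $\mathcal P_k$ be the space of polynomials in $x$ of degree at most $k$, where $k$ will be fixed together with $\delta$. Choose integral linear forms $l_i$ whose powers of degree at most $k$ span $\mathcal P_k$. Put $a_{ij}=1+jhl_i$ for $1\le j\le k$. The $j$th finite difference of $r\mapsto(1+rl_i)^{-1}$ at $0$ with step $h$, divided by $(-h)^jj!$, tends to $l_i^j$. Hence there are rational linear maps
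\[
\mathcal P_k\to\operatorname{span}\{1,\ 1/a_{ij}\},\quad f\mapsto f^h,\qquad\text{with $f^h\to f$ in $C^\infty(\hG)$ as $h\to0$.}
\]

\noindent\textbf{The Basic Construction.} Let $W=f^h$, where $f$ is rational and lies in a given bounded subset of $\mathcal P_k$. Since $\beta$ is small, $\beta W=\mathrm{const}+\sum c_{ij}/a_{ij}$ with $|c_{ij}|<2h$. For each $(i,j)$ take a rational curve of area $a_{ij}/h$ and a curve of genus $g$ and area $na_{ij}/h$, where the positive integers $g,n$ satisfy $(2g-2)h/n=2h-c_{ij}$. Add elliptic curves of areas $z_i+\eta$ and $1+\eta-z_i$ for $1\le i\le4$, and of areas $\frac12+\eta'\pm s$. Further elliptic curves of constant area raise the dimension at will. Then
\[
\sum\frac{2-2g(C_i)}{a_i}=\beta W+\mathrm{const},
\]
and the product of the areas is a constant multiple of $v=v_1v_2$, where
\[
v_1(s)=(\tfrac12+\eta')^2-s^2,\qquad v_2(x)=\prod_{i=1}^4(z_i+\eta)(1+\eta-z_i)\prod a_{ij}^2.
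\]

\begin{proposition}\label{reduction}
If $\nu_\om$ is bounded below on the compatible K\"ahler potentials of $X_t$, it is bounded below on $\cH_\om$.
\end{proposition}

\begin{proof}
We use the continuity argument of \cite[Theorem 2]{AJL}. Take $\om$ compatible and consider
\[
r(\mathrm{Scal}(\om_\vp)-\bar S)=(1-r)(\operatorname{tr}_{\om_\vp}\om'-n),
\]
where $\bar S$ is the mean scalar curvature. For small $r_0>0$, solving a Laplace equation gives a compatible K\"ahler form $\om'\in[\om]$ such that $\om$ is a solution at $r=r_0$. The linearization at a solution is self-adjoint with kernel the constants. On functions coming from $Y$ it is induced by an elliptic operator on $Y$. So the set of $r\in[r_0,1)$ with a compatible solution $\vp_r$ is open.

A solution minimizes $r\nu_\om+(1-r)J_{\om'}$ on all of $\cH_\om$ \cite{BeB,CC}. Here $J_{\om'}$ is Chen's functional, which is comparable to $J$ up to additive constants. Since $\nu_\om(\vp_r)\ge-C$, both $J(\vp_r)$ and the entropy of $\vp_r$ are bounded while $r$ stays away from $1$. The estimates of Chen and Cheng \cite{CC} then bound all derivatives of the metric, so the set is closed. Thus $r\nu_\om+(1-r)J_{\om'}\ge-C$ on $\cH_\om$ for all $r\in[r_0,1)$. Let $r\to1$.
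\end{proof}

\subsection{Slices}
Fix a function $G\le0$ on $(\C^*)^2$ which is smooth off $Z$, vanishes outside a compact set, and equals $\log\operatorname{dist}(\cdot,Z)^2$ near $Z$. Put
\[
m(x)=(\gamma s-z_1-\dots-z_4)_+.
\]
The \emph{slices} of a continuous potential $\vp$ on $Y$ are the functions
\[
\vp_x(\zeta)=\inf_\sigma\big(\vp(\sigma,\zeta)-\langle x,\sigma\rangle\big).
\]
They are concave in $x$, and psh in $\zeta$ by Kiselman's principle. Fix a smooth K\"ahler potential $\vp^0$. It differs by a bounded function from $h_\Pi(\xi)+\frac\gamma2\min(0,\max(G,\sigma_0,\dots,\sigma_4))$. Taking the infimum gives, uniformly in $x$,
\begin{equation}\label{model}
\vp^0_x=h_{P_x}(\rho)+m(x)G+O(1).
\end{equation}

Let $S$ be the blow-up of $\PP^1\times\PP^1$ at $Z$, and let $F$ be the union of the $N$ exceptional curves. A psh function on $(\C^*)^2$ has \emph{type} $(P,m)$ if its difference with $h_P+mG$ extends continuously to $S$. We view it as a potential on $S$, so that its curvature does not include $m[F]$. For almost every $x$, in $\hG$ or in one of its facets, $\vp_x$ has type $(P_x,m(x))$. For smooth K\"ahler $\vp$ it is the potential of the reduced metric, and is smooth away from the toric boundary of $S$. The continuous case follows by uniform approximation.

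On each type we have the Monge--Amp\`ere energy
\[
E(\phi)-E(\phi')=\frac16\int_S(\phi-\phi')(\om_\phi^2+\om_\phi\wedge\om_{\phi'}+\om_{\phi'}^2).
\]
We also have the energies $E_F$ and $E_\partial$ of the restrictions to $F$ and to the four boundary curves. All three are increasing and concave. We normalize them to vanish at $\vp^0_x$ if $m>0$, and at $h_P$ if $m=0$. For a continuous convex function $u$ on $P$ we then have $E(u^*)=-\int_Pu$ and $E_\partial(u^*)=-\int_{\partial P}u$.

Let $dz'$ denote Lebesgue measure on the facets of $\Gamma$. Define a signed measure on $\hG$, and a functional on functions on $\Pi$, by
\begin{gather*}
\varpi=W\,dx+\beta^{-1}dz'\,ds+(\beta\gamma)^{-1}dz|_{s=\pm1/2},\\
\cL(u)=\int v\Big(\int_{\partial P_x}u\Big)dx+\int v\Big(\int_{P_x}u\Big)d\varpi.
\end{gather*}
This is Donaldson's functional for the bundle with fiber $V$. The blow-up is recorded by the measure
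\[
\mu=Nv\big(\beta^{-1}m\,dx+\tfrac12m^2\varpi\big).
\]
We lift $\mu$ to $\Pi$ by means of the section $y(z)=(0,(z_2-z_1)/\kappa)$. Finally, let $dV$ be Haar measure on the torus with coordinates $(w,\zeta)$, and put $\fm_\vp=\gamma^{-1}\MA(\vp)$ on this torus.

\begin{proposition}\label{formula}
Suppose that $\cL(1)=\mu(1)$. On compatible potentials with bounded Laplacian, $\nu_\om$ agrees up to a positive factor and a bounded term with
\begin{multline*}
\cM(\vp)=\beta^{-1}\int v\log\frac{d\fm_\vp}{dV}\,d\fm_\vp\\
+\int v\big(\beta^{-1}E_F(\vp_x)-E_\partial(\vp_x)\big)dx-\int vE(\vp_x)\,d\varpi.
\end{multline*}
\end{proposition}

\begin{proof}
Let $\Omega$ be a meromorphic form of top degree on $X_t$. Chen's formula and the Poincar\'e--Lelong equation give, up to normalization,
\[
\nu_\om=\int\log\frac{\MA}{|\Omega|^2}\,\MA+\sum_D\operatorname{ord}_D(\Omega)E_D+\bar SE_{X_t},
\]
where $E_D$ is the energy of the restriction to the divisor $D$. Take for $\Omega$ the product of the invariant form on the torus of $V$ with meromorphic one-forms on the $C_i$. The first factor has simple poles on the toric divisors and order $6-5=1$ on the exceptional divisors.

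On compatible potentials each of these energies has first variation $\int\dot\vp\,v\,\MA$, taken over $Y$ or over a divisor of $Y$. The one exception is the fiber over a point of $C_i$, which gives the weight $v/a_i$ on $Y$. By symplectic reduction, $\fm_\vp$ pushes forward to $dx\otimes\MA(\vp_x)$, and likewise on invariant divisors. So each energy is an integral, over the moment image, of energies of slices.

The toric divisors over $\partial\hG$ give the boundary part of $\varpi$. The other toric divisors give $E_\partial$, and the exceptional divisors give $E_F$. The cover $\tilde\zeta\mapsto\zeta$ has degree $\beta^{-2}$, and degree $\beta^{-1}$ on the boundary curves. Also $|dz_0|=\gamma\,ds$. Dividing by $\gamma/\beta$, we obtain the formula with $W$ replaced by $W+\mathrm{const}$. This constant is zero, because $\nu_\om$ is unchanged when a constant is added to $\vp$, and so is $\cM$ by hypothesis.

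All terms other than the entropy with respect to a smooth volume form are continuous under uniform convergence of potentials. So the formula extends from smooth potentials to those with bounded Laplacian.
\end{proof}

\section{Convex functions on the moment polytope}\label{convex}

Nothing in this section depends on $t$. Put $K=40$. The slices of $\cL$ and $\mu$ are
\begin{gather*}
\cL_s(u)=\int_\Gamma v_2\Big(W\int_{P_x}u+\int_{\partial P_x}u\Big)dz+\beta^{-1}\int_{\partial\Gamma}v_2\Big(\int_{P_x}u\Big)dz',\\
\mu_s=Nv_2\big(\beta^{-1}m\,dz+\tfrac12m^2(W\,dz+\beta^{-1}dz')\big).
\end{gather*}
Thus $\cL=\int v_1\cL_s\,ds$ and $\mu=\int v_1\mu_s\,ds$, apart from the faces $s=\pm\frac12$. We cut $\Pi_s$ into two cells $C_s^\pm=\{\pm\ell_s\ge0\}$, where
\[
\ell_s(z,y)=y_2+sy_1+(z_1-z_2)/\kappa.
\]
Note that $\ell_s(z,y(z))=0$. The cost of bending a function along this cut is going to be
\[
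\tau(s)=N^{7/4}\beta^{-1}v_2(0,s)\gamma^6s^7.
\]
For $s\ge0$ and an affine function $p(z,y)$, put
\[
R_s^\pm(p)=\cL_s(1_{C_s^\pm}p)-\tfrac12\mu_s(p)\mp\tau(s)\,\partial p/\partial y_2.
\]
We write $\|p\|$ for a fixed norm on affine functions.

\subsection{The choice of the weight}

\begin{lemma}\label{bump}
Let $g\ge0$ be continuous on a polytope $\Sigma\subset\R^d$ and positive in its interior. There is a continuous function $W_\Sigma$, equal to $5$ near $\partial\Sigma$, such that $\int gW_\Sigma U\ge0$ for every convex $U\in L^1(g)$, with equality exactly when $U$ is affine. It has all the affine symmetries of $(\Sigma,g)$.
\end{lemma}

\begin{proof}
Let $x_0$ be the barycenter of $g$. Push the measure $g\,dx$ forward by the homothety with center $x_0$ and ratio $r$, and average over $r\in[\frac14,\frac12]$. The result has a continuous density $\bar g$, supported in the interior. Put $W_\Sigma=5(1-\bar g/g)$. The claim follows from $U(x_0+r(x-x_0))\le rU(x)+(1-r)U(x_0)$ and Jensen's inequality.
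\end{proof}

Let $v_0=\prod_1^4z_i(1-z_i)$. Apply the lemma to the two polytopes $\Gamma^\pm=\Gamma\cap\{\pm(z_1-z_2)\ge0\}$ with $g=v_0$. The results glue to a continuous function $W_0$ on $\Gamma$. Apply it also to the two halves $\hG^\pm=\hG\cap\{\pm s\ge0\}$ with $g=s^K(\frac14-s^2)v_0$. This gives a continuous function $W_1$ on $\hG$. We call the corresponding points $(x_0,0)$ the \emph{base points} of $C_s^\pm$ and of $\Pi^\pm$.

For a function $W^*$ on $\hG$ put
\[
\Lambda_s[W^*](u)=\int_\Gamma v_2\Big((W^*-4)\int_{P_x}u+\int_{\partial P_x}u\Big)dz.
\]

\begin{proposition}\label{weight}
The weight $W$ in the Basic Construction can be chosen with the following properties, where $C$ depends only on $c$.
\begin{itemize}
\item[(A)] $R_s^\pm=O(s^K)$ as $s\downarrow0$.
\item[(B)] $\cL(1_{\Pi^\pm}p)=\mu(1_{\Pi^\pm}p)$ for every affine function $p$ on $\Pi$.
\item[(C)] $W+4=(1-s^K)W'+s^KW''$, where $|W'-W_0|+|W''-W_1|\le C\delta$. The expression $R_s^\pm(p)-s^K\Lambda_s[W''](1_{C_s^\pm}p)$ is a polynomial in $s\ge0$, and this polynomial is bounded by $C\delta s^K\|p\|$ on $[-\frac12,\frac12]$.
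\end{itemize}
\end{proposition}

\begin{proof}
The function $v_2W$ is a polynomial, and the line $y_2+sy_1=0$ always crosses the two vertical sides of $P_x$. Hence $R_s^\pm(p)$ is a polynomial in $s$, of degree bounded in terms of $k$. Conditions (A) and (B) form a finite system of inhomogeneous linear equations for $f$, with rational coefficients. We divide the equations belonging to $p=y_1$ and $p=y_2$ by $\beta$.

Now let $h,\beta,\dots,\eta'$ tend to zero as in \eqref{order}. The area and perimeter of $P_x$ tend to $1$ and $4$. Its center, divided by $\beta$, tends to $(\varsigma(z_3),\varsigma(z_4))$, where $2\varsigma(r)=(c-r)_+-(r-1+c)_+$. The terms coming from $\partial\hG$, from $\mu$ and $\tau$, and from the region $|z_1-z_2|\le\kappa$ all tend to zero. So the system converges to
\begin{equation}\label{limit}
\partial_s^j\big|_{s=0}\int_{\Gamma^\pm}v_0(f+4)\,\mathsf e\,dz=0\quad(j<K),\qquad\int_{\hG^\pm}(\tfrac14-s^2)v_0(f+4)\,\mathsf e\,dx=0.
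\end{equation}
Here $\mathsf e$ runs over $1,z_1,\dots,z_4,\varsigma(z_3),\varsigma(z_4)$, and in the second group also over $s$.

These functionals are linearly independent distributions with compact support. They are therefore independent on some $\mathcal P_{k_0}$, with $k_0$ depending only on $c$. The function $f+4=(1-s^K)W_0+s^KW_1$ satisfies \eqref{limit}, if we assign the zero jet to its second term. This follows from Lemma \ref{bump} and the symmetries $z_3\mapsto1-z_3$, $z_4\mapsto1-z_4$.

Choose rational polynomials $\widetilde W_0(z)$ and $W''(x)$ within $\delta$ of $W_0$ and $W_1$. We look for a solution of the form
\[
f=(1-s^K)\widetilde W_0+s^KW''-4+f_1,\qquad f_1\in\mathcal P_{k_0}.
\]
This fixes $k$. At $f_1=0$ the error in \eqref{limit} is $O(\delta)$. So, when the remaining parameters are small, the true system has a rational solution with $\|f_1\|\le C\delta$. This proves (A), (B) and the first part of (C).

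The polynomial in (C) vanishes to order $K$ at $0$. It is as close as we please in $C^K$ to
\[
\int_{\Gamma^\pm}v_0\big((1-s^K)\widetilde W_0+f_1\big)p(z,0)\,dz,
\]
whose $C^K$ norm is $O(\delta)\|p\|$. Taylor's formula finishes the proof.
\end{proof}

From now on $W$ is this weight. By (B), Proposition \ref{formula} applies. By (C), $|W|$ is bounded by an absolute constant, and $0<W<2$ wherever $m>0$.

\begin{lemma}\label{coercive}
There is $c_0>0$, independent of $s$ and of $\delta,\dots,\eta'$, such that
\[
\Lambda_s[W'](1_{C_s^\pm}u)\ge c_0\int_{C_s^\pm}v_2u,\qquad\int_{\pm s\ge0}s^Kv_1\Lambda_s[W''](u)\,ds\ge c_0\int_{\Pi^\pm}s^Kvu
\]
for all convex $u\ge0$ vanishing at the base point of $C_s^\pm$, respectively of $\Pi^\pm$.
\end{lemma}

\begin{proof}
We treat both cases by a compactness argument, as in \cite{Don}. If the claim fails, there are parameters tending to zero and functions $u_j$ such that the integral on the right is $1$ and the left side has $\limsup\le0$. The domains tend to $\Sigma\times[-\frac12,\frac12]^2$ and the weights tend to $g$ and $W_\Sigma$, in the notation of Lemma \ref{bump}. We may assume that $u_j\to u$ locally uniformly in the interior. Put $U(x)=\int u(x,y)\,dy$.

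The terms involving $\partial P_x$ stay bounded. By convexity, the integral of $u_j$ over a collar of width $\ep$ in $P_x$ is at most $C\ep(\int_{\partial P_x}u_j+u_j(x,0))$. So $\int_{P_x}u_j\to U$ in $L^1$ on the support of $W_\Sigma-5$. Convexity along rays from $y=0$ also gives $\int_{\partial P_x}u_j\ge6\int_{P_x}u_j-2u_j(x,0)$. By Fatou's lemma,
\begin{align*}
0&\ge1+\int g(W_\Sigma-5)U+\int g\big(6U-2u(\cdot,0)\big)\\
&=\Big(1-\int gU\Big)+\int gW_\Sigma U+2\int g\big(U-u(\cdot,0)\big).
\end{align*}
The last three terms are nonnegative, so they all vanish. Thus $u(\cdot,0)=U$ is affine, nonnegative, and zero at an interior point. Hence $U=0$, which contradicts $\int gU=1$.
\end{proof}

\subsection{Thin parallelograms}
Let $0<s\le\frac12$. By Dirichlet's theorem there is a primitive vector $e=(n_1,-n_2)$ with $1\le n_2\le\sqrt N$ and $|sn_1-n_2|\le s/\sqrt N$. In particular $n_1\ge1$. Complete it to a basis of $\Z^2$ by $e'=(n_1',-n_2')$, where $n_2n_1'-n_1n_2'=1$ and $0\le n_2'<n_2$. Then
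\[
|sn_1'-n_2'|=|s+n_2'(sn_1-n_2)|/n_2\le2s.
\]
Both vectors have length $O(\sqrt N/s)$. Let $C_1\ge18$ be an absolute constant, to be fixed in the next proof, and put
\[
r=C_1\gamma s,\qquad Q=Q(s)=[0,Nr]e+[0,r]e',\qquad\vartheta=3\sqrt N\,rs.
\]
The parallelogram $Q$ has area $Nr^2$, and $y_2+sy_1$ varies on it by at most $\vartheta$. Since $\gamma$ is small, $y(z)+2(Q-Q)$ lies in the interior of $P_x$ whenever $m(x)>0$.

By a \emph{segment} we mean a maximal segment of $\{m>0\}$ in the direction $\partial_{z_1}-\partial_{z_2}$ which meets the interior of $\hG$. The functions $s$ and $m$ are constant on it. Its ends lie on $z_1=0$ and $z_2=0$, and $z_1$ varies along it by at most $\gamma s$.

\begin{definition}
A function $b$ on $\{m>0\}$ is \textbf{\emph{admissible}} for a function $u$ on $\Pi$ if there are translates $Q_x\subset\operatorname{int}P_x$ of $Q(s)$ such that $u(x,\cdot)\le-b(x)$ on $Q_x$, and both $b(x)$ and $Q_x$ vary affinely along every segment.
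\end{definition}

For convex $u$, let $\pi^\pm$ be supporting affine functions at the base points of $\Pi^\pm$, and put
\[
\|u\|=\sum_\pm\int_{\Pi^\pm}s^Kv\,(u-\pi^\pm).
\]
The main result of this section is the following.

\begin{proposition}\label{toric}
Every continuous convex function $u$ on $\Pi$ has an admissible function $b$ with $\cL(u)+\mu(b)\ge\frac12c_0\|u\|$.
\end{proposition}

\begin{proof}
\emph{Step 1: definition of $b$.} For $|s|<\frac12$ let $p_\pm$ be supporting affine functions of $u|_{\Pi_s}$ at the base points of $C_s^\pm$, chosen measurably in $s$. Put $p=\frac12(p_++p_-)$. For $s=\frac12$ put $p=\pi^+$. In both cases $u-p\ge0$.

At points of $\{m>0\}\cap\partial\hG$ let $D$ be the maximum of $u-p$ on $y(z)+(Q-Q)$. Extend $D$ affinely along segments. Let $Q_x$ be a translate of $Q$ on which $p(z,\cdot)$ attains its maximum at a vertex placed at $y(z)$, using the same vertex for all $z$. By convexity,
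\[
b=-p(z,y(z))-D
\]
is admissible. Since $u-p$ is convex and nonnegative, on $\partial\hG$ we have
\begin{equation}\label{mean}
D\le\frac C{Nr^2}\int_{y(z)+2(Q-Q)}(u-p)\,dy,
\end{equation}
with $C$ absolute.

By (B), the contribution of $\Pi^\pm$ to $\cL(u)+\mu(b)$ does not change if we subtract $\pi^\pm$ from $u$ and $p$. So on each half we may assume that $\pi^\pm=0$ and $u\ge0$. For $C_1$ large, \eqref{mean} gives $\frac12Nm^2D\le\int_{P_x}u$ on $s=\frac12$. Hence the faces $s=\pm\frac12$ contribute nonnegatively.

Write $\cL_s'=\cL_s-s^K\Lambda_s[W'']$, and let $\tilde u=u-p_\pm$ on $C_s^\pm$. Put
\[
I=\int_{\Pi_s}v_2u,\qquad I_0=\int_{\Pi_s}v_2\tilde u,\qquad I_1=\beta^{-1}\int_{\partial\Gamma}v_2\Big(\int_{P_x}\tilde u\Big)dz'.
\]
Since $u\ge0$ is convex, $\|p_\pm\|\le CI$ with $C$ absolute. By Lemma \ref{coercive},
\begin{equation}\label{split}
\cL_s'(u)\ge\tfrac12c_0I_0+I_1+\sum_\pm\cL_s'(1_{C_s^\pm}p_\pm).
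\end{equation}
We claim that, with $C$ depending only on $c$,
\begin{equation}\label{claim}
\cL_s'(u)+\mu_s(b)\ge-C\delta s^KI.
\end{equation}
The proposition follows from \eqref{claim} and the second inequality of Lemma \ref{coercive}.

\emph{Step 2: proof of \eqref{claim} for $s>0$.} Write $p_+-p_-=\lambda\ell_s+p_0$, where $p_0$ does not involve $y_2$. By (C), the sum in \eqref{split} is $\mu_s(p)+\tau\lambda+O(\delta s^KI)$. So it suffices to show that
\begin{equation}\label{goal}
\mu_s(D)\le\tfrac12c_0I_0+I_1+\tau\lambda.
\end{equation}

On the support of $\mu_s$ we have $m\le\gamma s$, and $v_2$ varies by a factor of at most $2$. Since $D$ is affine along segments,
\[
\mu_s(D)\le CN(\gamma s)^2\beta^{-1}\int_{\{m>0\}\cap\partial\Gamma}v_2D\,dz'.
\]
On $y(z)+2(Q-Q)$ we have $u-p\le\tilde u+\vartheta|\lambda|+C\|p_0\|$. Put $M=N\beta^{-1}v_2(0,s)(\gamma s)^5$. Then \eqref{mean} gives
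\[
\mu_s(D)\le CC_1^{-2}I_1+CM\big(\vartheta|\lambda|+\|p_0\|\big),
\]
with $C$ absolute. We fix $C_1$ so that $CC_1^{-2}\le1$.

Next, $\tilde u\ge(\mp(\lambda\ell_s+p_0))_+$ on $C_s^\pm$. Use the coordinates $(z,y_1,\ell_s)$ in a small box centered at $z=(\frac12,\frac12,\frac12,\frac12)$, $y=0$. Below, $C'$ may depend on $\kappa$ but not on $\gamma$. If $\lambda<0$, adding the values at $\pm\ell_s$ and integrating gives $|\lambda|\le C'I_0$. Also $|p_0|\ge\|p_0\|/C'$ on a fixed fraction of the values of $(z,y_1)$. For these values, $\tilde u\ge|p_0|/2$ on an interval of $\ell_s$ of length at least $\min(1,\|p_0\|/|\lambda|)/C'$. Hence
\[
\|p_0\|\le C'\big(I_0+\sqrt{I_0|\lambda|}\big)\le\vartheta|\lambda|+C'I_0/\vartheta.
\]

Now $\tau=N^{3/4}M\gamma s^2$, whereas $M\vartheta=3C_1N^{1/2}M\gamma s^2$. So $2CM\vartheta\le\tau$ as soon as $N$ exceeds an absolute constant. We conclude that
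\[
\mu_s(D)\le I_1+\tau\lambda+C'(\tau+M/\vartheta)I_0.
\]
Both $\tau$ and $M/\vartheta$ tend to zero with $\gamma$, uniformly in $s$. This proves \eqref{goal}.

\emph{Step 3: proof of \eqref{claim} for $s<0$.} Here $\mu_s=0$. Put $\ep=\beta\gamma|s|$. If the entry $-\gamma s$ were absent from \eqref{rectangle}, then $\cL_s'(1_{C_s^\pm}p_\pm)$ would be given by the same polynomial as for $s>0$. By (C) it would be
\[
O(N^2\beta^{-1}\gamma^5|s|^5+\delta s^K)I=\big(o(\ep)+O(\delta s^K)\big)I.
\]
That entry moves one side of $P_x$ inwards by $\ep$ when $z_3\le1-c$, and by at most $\ep$ otherwise. Moving it by $\ep$ changes $(W'-4)\int_{P_x}p_\pm+\int_{\partial P_x}p_\pm$ by
\[
\ep\Big(2p_\pm(z,0)-W'\big(p_\pm(z,0)+\tfrac12\partial p_\pm/\partial y_1\big)+O(\beta)I\Big).
\]
The term containing $W'$ has integral $O(\delta)I$ over $\Gamma^\pm$, by Lemma \ref{bump}. The region $z_3>1-c$ causes an error of at most $Cc\,\ep I$, with $C$ absolute. The region $|z_1-z_2|\le\kappa$ and the facets of $\Gamma$ cause errors $o(\ep)I$. Therefore
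\[
\sum_\pm\cL_s'(1_{C_s^\pm}p_\pm)\ge(1-s^K)\,\ep\,\big(2(I-I_0)-I\big)-C\delta s^KI.
\]
Since $2\ep\le c_0/2$, this and \eqref{split} give \eqref{claim}.
\end{proof}

\section{The Mabuchi energy at Diophantine parameters}\label{lower}

In this section $t$ is as in Theorem \ref{family} (1). Constants may depend on $t$ and on the parameters \eqref{order}, but not on the potential.

Let $\vp$ be a smooth K\"ahler potential on $Y$. Let $\Psi(\xi)$ be the maximum of $\vp$ over the arguments of $\zeta_1$ and $\zeta_2$. It is convex, and $u=\Psi^*$ is continuous on $\Pi$. The slices of $\Psi$ are $\psi_x=u(x,\cdot)^*$, and $\vp_x\le\psi_x$. Let $b$ be given by Proposition \ref{toric}.

\subsection{Estimates on the blown-up surface}

\begin{lemma}\label{identity}
If $\phi$ has type $(P_x,m(x))$, $\psi$ has type $(P_x,0)$, and $\phi\le\psi$, then
\[
E(\phi)\le E(\psi)-\frac{m^2}6\sum_Z\psi-\frac m3E_F(\phi)+C.
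\]
\end{lemma}

\begin{proof}
On $S$ we have $dd^c(\phi-\psi)=\om_\phi-\om_\psi+m[F]$. Differentiating in $\phi$ and in $\psi$ shows that, on smooth potentials,
\[
\frac16\int_S(\phi-\psi)(\om_\phi^2+\om_\phi\wedge\om_\psi+\om_\psi^2)-E(\phi)+E(\psi)-\frac{m^2}6\sum_Z\psi-\frac m3E_F(\phi)
\]
is constant. By uniform approximation the same holds for continuous potentials. At $(\vp_x^0,h_{P_x})$ the expression is bounded uniformly in $x$, by \eqref{model} and the Chern--Levine--Nirenberg inequality. The integral is nonpositive when $\phi\le\psi$.
\end{proof}

The next lemma is the only place where the Diophantine condition is used.

\begin{lemma}\label{surface}
There is a function $d\ge0$ on $\{m>0\}$, convex along segments, such that for almost every $x$ in this set or in one of its faces on $\partial\hG$,
\begin{align}
E_F(\vp_x)&\ge Nmb+\int G\,\MA(\vp_x)-\frac{6d}r-\frac Cs,\label{EF}\\
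-E(\vp_x)&\ge\int_{P_x}u+\frac12Nm^2b+\frac d3-\frac Cs.\label{EE}
\end{align}
\end{lemma}

\begin{proof}
Use the coordinates $A=\zeta^e$, $B=\zeta^{e'}$ on $(\C^*)^2$. Let $S'$ be the blow-up at $Z$ of the corresponding $\PP^1\times\PP^1$. The values $A_j=t^{jn_1}$ of $A$ on $Z$ are at mutual distance at least $e^{-C/s}$. Put $g_1=\prod(A-A_j)$. Let $g_2$ be $B$ minus the polynomial in $A$ of degree less than $N$ which interpolates $B$ on $Z$. The sections $g_1,Bg_1,g_2$ of $\mathcal O(N,1)$ generate the ideal of $Z$. Define
\begin{gather*}
\phi_Q=N\log(1+|A|^2)+\log(1+|B|^2),\\
G'=\log\big(|g_1|^2+|Bg_1|^2+|g_2|^2\big)-\phi_Q-\mathrm{const},\qquad\sup G'=0.
\end{gather*}

The coefficients of $g_2$ are at most $e^{C/s}$. So $e^{G'}$ is at least $e^{-C/s}$ times the squared Fubini--Study distance to $Z$. On a neighborhood of $Z$ of size comparable to $s$, the change of coordinates distorts distances by $O(1/s)$. Hence
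\begin{equation}\label{green}
G-C/s\le G'\le0.
\end{equation}

Write $Q_x=Q+y_x$, and consider
\[
\chi=r\phi_Q+mG'+\langle y_x,\rho\rangle+b-1.
\]
Admissibility gives $\chi\le h_{Q_x}+b\le\psi_x$. Let $\om_Q=dd^c\phi_Q$, and let $\om'$ be the pullback of the Fubini--Study form by $(g_1:Bg_1:g_2)$. On $S'$ the curvature $\om_\chi=(r-m)\om_Q+m\om'$ is a K\"ahler form. Moreover
\[
[F]=dd^cG'+\theta,\qquad\theta=\om_Q-\om'\le\frac2r\,\om_\chi.
\]
Since $\rho=0$ on $Z$, \eqref{green} gives $E_F(\chi)\ge Nmb-C/s$.

The function $\vp_x-\chi$ tends to $+\infty$ at the boundary of the torus, because $Q_x\subset\operatorname{int}P_x$. Let $\chi'$ be the psh envelope on $S'$ of $\min(\vp_x,\chi)$, and put
\[
d=\frac16\int_{S'}(\chi-\chi')(\om_\chi^2+\om_\chi\wedge\om_{\chi'}+\om_{\chi'}^2).
\]
Along a segment $\om_\chi$ is constant and $\vp_x-\chi$ is concave. The envelope and the energy are concave and increasing, so $d$ is convex. By (F1),
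\[
\MA(\chi')\le1_{\{\chi'=\vp_x\}}\MA(\vp_x)+1_{\{\chi'=\chi\}}\MA(\chi).
\]

Integration by parts now gives
\begin{align*}
E_F(\chi')-E_F(\chi)&=\frac12\int(\chi'-\chi)\,\theta\wedge(\om_\chi+\om_{\chi'})+\int G'\big(\MA(\chi')-\MA(\chi)\big)\\
&\ge-\frac{6d}r+\int G'\,\MA(\vp_x).
\end{align*}
As $\vp_x\ge\chi'$, this proves \eqref{EF}.

For \eqref{EE}, let $\phi=\max(\vp_x,\chi)$. It has the same type as $\vp_x$. We have
\[
d\le\int(\chi-\chi')\,\MA(\chi')\le\int(\phi-\vp_x)\,\MA(\vp_x)\le3\big(E(\phi)-E(\vp_x)\big).
\]
Furthermore $\phi\le\psi_x$, $E_F(\phi)\ge E_F(\chi)$, and $\psi_x\ge b$ on $Z$. Lemma \ref{identity} therefore gives $E(\phi)\le-\int_{P_x}u-\frac12Nm^2b+C/s$.
\end{proof}

\subsection{The entropy}
Let $\xi^\pm$ be the gradients of $\pi^\pm$, and put $\Theta=\int(\Psi-\vp)\,d\fm_\vp\ge0$. We view $s$ as a function on $Y$ through the moment map.

\begin{lemma}\label{tail}
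$\displaystyle\int_{\{\pm s>0\}}\log(1+|\xi-\xi^\pm|)\,d\fm_\vp\le C\log(2+\Theta+\|u\|)$.
\end{lemma}

\begin{proof}
The two signs are treated alike, so take $+$. After translating in the torus and adding a constant we may assume $\pi^+=0$. Then $u\ge0$ and $\Psi(0)=0$. Let
\[
\vp^+=\inf_{a\ge0}\big(\vp(\sigma_0-a,\sigma_1,\dots,\sigma_4,\zeta)+\gamma a/2\big).
\]
This function is psh and locally $C^{1,1}$. It equals $\vp$ where $s\ge0$, and elsewhere it is affine in $\sigma_0$ with constant slope. So $\MA(\vp^+)=1_{\{s>0\}}\MA(\vp)$. Let $o$ be the base point of $\Pi^+$. Since $m=0$ there, $\vp^+$ lies between $\langle o,\xi\rangle$ and $h_{\Pi^+}$, up to constants depending on $\vp$.

For $0<\ep<\frac14$ put $\Pi(\ep)=(1-\ep)\Pi^++\ep o$. Let $\chi$ be the psh envelope on $V$ of $\min(\vp^+,h_{\Pi(2\ep)}+1)$. It is less singular than $(1-2\ep)\vp^++2\ep\langle o,\xi\rangle$. By (F2), its mass is at least $(1-2\ep)^7$ times that of $\vp^+$. The measure $\MA(h_{\Pi(2\ep)})$ is carried by $\{\xi=0\}$, where $\chi\le0$. So (F2) also shows that $\vp\le h_{\Pi(2\ep)}+1$ on $\{s>0\}$, outside a set of $\fm_\vp$-measure $C\ep$.

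Outside a further set of measure $\ep$ we have $\Psi-\vp\le\Theta/\ep$. By convexity $u\le C\ep^{-K-7}\|u\|$ on $\Pi(\ep)$, whence
\[
\Psi\ge h_{\Pi(2\ep)}+\ep|\xi|/C-C\ep^{-K-7}\|u\|.
\]
Thus $|\xi|\le C\ep^{-K-8}(1+\Theta+\|u\|)$ on $\{s>0\}$, outside a set of measure $C\ep$. Integrating this tail estimate proves the lemma.
\end{proof}

\begin{lemma}\label{entropy}
There is an absolute constant $\alpha>0$ such that
\[
\int v\log\frac{d\fm_\vp}{dV}\,d\fm_\vp\ge\int v\big(\alpha(\Psi-\vp)-G\big)d\fm_\vp-C\log(2+\Theta+\|u\|).
\]
\end{lemma}

\begin{proof}
Fix $(\sigma,\rho_0)$. The psh function $\vp(\sigma,\cdot)-\Psi(\sigma,\rho_0)$ is at most $|\rho-\rho_0|$, and it vanishes somewhere on $\{\rho=\rho_0\}$. Up to translation, such functions form a compact family. By the uniform Skoda theorem \cite{Zer} there is an absolute $\alpha$ such that $e^{3\alpha(\Psi-\vp)}$ has uniformly bounded $dV$-integral over unit cubes in $\xi$. The same is true of $e^{-3G/2}$.

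Define $\mathsf f=\alpha(\Psi-\vp)-G-8\log(1+|\xi-\xi^\pm|)$ on $\{\pm s>0\}$. H\"older's inequality gives $\int e^{\mathsf f}dV\le C$. Apply the inequality $a\log a\ge a\mathsf f-e^{\mathsf f}$ to $a=d\fm_\vp/dV$, and use Lemma \ref{tail}.
\end{proof}

\subsection{Proof of Theorem \ref{family} (1)}
We estimate the terms of $\cM(\vp)$. By monotonicity, $-E_\partial(\vp_x)\ge\int_{\partial P_x}u-C$ for almost every $x$. Where $m=0$, monotonicity and concavity give
\[
0\le-E(\vp_x)-\int_{P_x}u\le\int(\psi_x-\vp_x)\,\MA(\vp_x).
\]
We use the upper bound where $W<0$, and the lower bound elsewhere. At a point with moment $x$ we have $\psi_x-\vp_x\le\Psi-\vp$. So the loss is at most $\sup|W|\int v(\Psi-\vp)\,d\fm_\vp$.

Where $m>0$ the measure $\varpi$ is positive, and we use Lemma \ref{surface}. The errors $C/s$ are integrable, because the slice of $\{m>0\}$ is a simplex of size $\gamma s$. Convexity along segments gives
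\[
\frac6r\int v_2\,d\ dz\le\frac6{C_1}\int_{\partial\Gamma}v_2\,d\ dz'.
\]
Since $C_1\ge18$, the terms containing $d$ have a nonnegative sum. The terms containing $b$ add up to $\mu(b)$. The term containing $G$ is compensated by Lemma \ref{entropy}. Altogether,
\[
\cM(\vp)\ge\Big(\frac\alpha\beta-\sup|W|\Big)\int v(\Psi-\vp)\,d\fm_\vp+\cL(u)+\mu(b)-C\log(2+\Theta+\|u\|).
\]
The first coefficient is positive because $\beta$ is small. By Proposition \ref{toric}, for some $c_1>0$,
\[
\cM(\vp)\ge c_1(\Theta+\|u\|)-C\log(2+\Theta+\|u\|).
\]
The right side is bounded below. Propositions \ref{formula} and \ref{reduction} complete the proof. \qed

\section{Roots of unity of order $q\to\infty$}\label{roots}

\begin{proposition}\label{unstable}
Let $t$ be a root of unity of sufficiently large order $q$. There are $c_2>0$ and compatible potentials $\vp_T$ on $X_t$, with bounded Laplacian, such that for all $T\ge1$
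\[
\cM(\vp_T)\le-c_2T+C,\qquad|\vp_T-\vp^0|\le CT.
\]
\end{proposition}

\begin{proof}
In this proof $C$ may depend on $q$ but not on $T$. Constants in $O(\cdot)$ depend on neither.

\emph{Step 1: a convex function.} Put $s_0=1/q$, $\ep=s_0^8$ and $\ell=\ell_{s_0}$. We call $\{|s-s_0|\le\ep\}$ the \emph{window}. By rescaling a fixed bump function, choose $\varrho(s)\ge0$ supported in the window with $\int\varrho\,ds=\ep$ and $\varrho^{(j)}=O(\ep^{-j})$. Let $U(s)$ vanish for $s\ge s_0+\ep$, with $U''$ equal to a large fixed multiple of $\ep^{-4}$ on the window and to zero elsewhere. The two functions $\pm\varrho\ell+\ep^2\ell^2+U$ are then convex near $\Pi$. So is their maximum
\[
u=\varrho(s)|\ell|+\ep^2\ell^2+U(s).
\]

On $\Pi^-$ the function $U$ is affine, and on $[0,2s_0]$ it is $O(\ep^{-3})$. By (A) and (B), $\cL(U)-\mu(U)=O(\ep^{-3}s_0^K)=O(\ep^2)$. In the window, (A) gives
\[
\cL_s(|\ell|)=\cL_s(|\ell_s|)+O(\ep)=2\tau(s_0)+O(\ep).
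\]
Hence
\begin{equation}\label{cost}
\cL(u)-\mu(U)=2v_1(s_0)\tau(s_0)\ep+O(\ep^2).
\end{equation}

\emph{Step 2: the potentials.} Mollify $u$ to a smooth convex $u'$ with $u\le u'\le u+\ep^2$. Let $u_\Pi$ be Guillemin's potential and put $\Psi=(u_\Pi+Tu')^*$. Let $\vp=\vp_T$ be the largest potential on $Y$ with $\vp\le\Psi$ on the torus. Clearly $|\vp-\vp^0|\le CT$.

The obstacle $\Psi-\vp^0$ is smooth, except that it tends to $+\infty$ at the exceptional divisor, where it can be truncated. By (F1), $\vp$ has bounded Laplacian and $\MA(\vp)\le\MA(\Psi)\le C\,dV$. So the entropy term of $\cM(\vp)$ is at most $C$.

The slice $\vp_x$ is the largest psh function below $\psi_x$ which is at most $mG+O(1)$ near $Z$. Indeed, if $\phi$ is such a function, then $\phi+\langle x,\sigma\rangle$ competes in the definition of $\vp$. We claim that, up to errors $O(\ep^2)T+C$,
\begin{align}
-E_\partial(\vp_x)&\le T\int_{\partial P_x}u,\label{u1}\\
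-E(\vp_x)&\le T\Big(\int_{P_x}u-\frac12Nm^2U\Big),\label{u2}\\
E_F(\vp_x)&\le-T\Big(NmU+\frac{N^2m^2\varrho}{4q}\Big).\label{u3}
\end{align}
If $m=0$ then $\vp_x=\psi_x$ and all three are equalities. This covers the region where $W<0$. Outside the window $u=U+O(\ep^2)$, so $|\vp_x-\vp_x^0+TU|\le O(\ep^2)T+C$ and the claims follow. Assume now that $m>0$ and that $s$ is in the window. Then $mq\le2\gamma$.

\emph{Step 3: proof of \eqref{u1}.} Let $y$ be an interior point of a side of $P_x$, say with $y_1\ge0$. Put $e=(-q,1)$ if $y+me\in P_x$. Otherwise $y$ is within $m$ of the top side, and we put $e=(-q,-1)$. In both cases $y+me\in P_x$, and $|\ell|$ is no larger there than at $y$. For $y_1<0$ reverse the signs.

Since $\zeta^e=1$ on $Z$, the description of $\vp_x$ gives
\[
\vp_x\ge m\log|\zeta^e-1|^2+\langle y,\rho\rangle-T\big(u(x,y)+\ep^2\big)-C.
\]
The monomial $\zeta^e$ vanishes on the boundary curve belonging to our side. Restricting to this curve and taking the supremum over $y$ proves \eqref{u1}.

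\emph{Step 4: proof of \eqref{u2}.} By continuity we may take $x$ rational. We have $\psi_x\le\psi':=h_{P_x}+a$, where $a=C-TU$. Consider the sup norms defined by $k\psi_x$ and $k\psi'$ on Laurent polynomials with exponents in $kP_x$. They are Hermitian up to factors polynomial in $k$, and the first dominates the second. By the min-max principle, the logarithmic volume ratio of two such Hermitian norms can only decrease on passing to a subspace.

Take the subspace of polynomials vanishing to order $km$ on $Z$, which is a space of sections on $S$. On $S$ the envelopes of the two weights are $\vp_x$ and, up to a bounded term, $\vp_x^0+a$. So (F4) gives
\[
a\big(|P_x|-\tfrac12Nm^2\big)-E(\vp_x)\le a|P_x|-E(\psi_x)+C.
\]
This is \eqref{u2}.

\emph{Step 5: proof of \eqref{u3}.} Put $H=2+T\varrho/q$ and
\[
g_1=\zeta_1^q/\zeta_2-1,\qquad g_2=\zeta_1^{-N/2}\prod_{j=1}^N(\zeta_1-t^j).
\]
Because $t^q=1$, these two functions cut out $Z$ transversally. Let $\mathcal D=\{|g_1|<\frac12,\ |\rho_1|<H\}$. On $\mathcal D$ the difference $\rho_2-q\rho_1$ is bounded, so for $y\in P_x$
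\[
\langle y-y(z),\rho\rangle\le q\rho_1\ell(z,y)+C\le T\varrho|\ell(z,y)|+C.
\]
Hence $\vp_x\le\psi_x\le\langle y(z),\rho\rangle-TU+C$ on $\mathcal D$.

For a suitable $C$ the function
\[
\mathcal G=\max\big(\log4|g_1|^2,\ \log|g_2|^2-NH/2+C\big)
\]
is nonnegative on $\partial\mathcal D$. It is maximal on $\mathcal D\setminus Z$ and has the same poles as $G$. The maximum principle gives
\[
\vp_x\le m\mathcal G+\langle y(z),\rho\rangle-TU+C\quad\text{on }\mathcal D.
\]
On each of the $N$ exceptional curves, $m\mathcal G$ restricts to a toric potential in the coordinate $g_2/g_1$. Up to a bounded term, its Legendre transform is the linear function on $[0,m]$ which vanishes at $0$ and has slope $NH/2$. Its energy is therefore at most $-NHm^2/4+C$. This proves \eqref{u3}.

\emph{Step 6: conclusion.} We have $\int m^2dz=2(\gamma s)^6/6!$. So, as $q\to\infty$,
\[
\beta^{-1}\int v\,\frac{N^2m^2\varrho}{4q}\,dx=\Big(\frac{N^{1/4}}{1440}+o(1)\Big)v_1(s_0)\tau(s_0)\ep.
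\]
Also $\ep=o(\tau(s_0))$, since $\tau$ vanishes to order exactly seven. Combining \eqref{cost}--\eqref{u3}, we find
\[
\cM(\vp_T)\le\Big(2-\frac{N^{1/4}}{1440}+o(1)\Big)v_1(s_0)\tau(s_0)\ep\,T+C.
\]
As $N^{1/4}>2880$, the coefficient of $T$ is negative for large $q$.
\end{proof}

\subsection{Proof of Theorem \ref{family} (2)}
Choose reference metrics depending smoothly on $t$. A K\"ahler potential on one fiber extends smoothly to the nearby fibers. So the infimum of $\nu_\om+f(J)$ is upper semicontinuous in $t$, and the set where it equals $-\infty$ is a $G_\delta$. By Proposition \ref{unstable} and (F3), this set contains all roots of unity of large order. These are dense in the unit circle. \qed

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{cor}}
The parameters in Theorem \ref{family} (1) have full measure in the circle, and those in (2) form a dense $G_\delta$. Both sets are uncountable, so each contains a transcendental number. Call these numbers $t$ and $t'$. Some automorphism of $\C$ sends $t$ to $t'$. As the family is defined over $\Q$, it carries $(X_t,L_t)$ to $(X_{t'},L_{t'})$. This proves Theorem \ref{main}.

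Part (1) of the corollary follows from Theorem \ref{main} and \cite[Theorem 1.1]{P3}. For part (2), every set in the $\sigma$-algebra generated by the Zariski closed subsets of an irreducible curve is countable or has countable complement, and our locus is of neither kind. For part (3), the lower bound makes $(X_t,L_t)$ K-semistable \cite{BHJ} and CM semistable at every level \cite{P1,P2}. These properties are algebraic, so they pass to $(X_{t'},L_{t'})$. \qed

\medskip
The three problems in \eqref{problems} now stand as follows.

\begin{center}
\begin{tabular}{l|l}
\textbf{Property of $\nu_\om$}&\textbf{Algebraic characterization}\\ \hline
Proper modulo automorphisms&Uniform K-stability \cite{BJ,DZ,Tru}\\
Bounded below on $\mathcal B_k$&CM semistability \cite{P1,P2}\\
Bounded below on $\cH_\om$, $L=-K_X$&K-semistability \cite{Li}\\
Bounded below on $\cH_\om$, any $L$&None (Theorem \ref{main})
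\end{tabular}

\smallskip
{\small Table 1.}
\end{center}

An algebraic number on the unit circle is either a root of unity or satisfies the hypothesis of Theorem \ref{family} (1), by Liouville's inequality. Our argument therefore leaves the following question open.

\begin{problem}
Let $(X,L)$ be defined over a number field. Is lower boundedness of the Mabuchi energy independent of the complex embedding of the field?
\end{problem}

\begin{thebibliography}{ACGT}
\bibitem[ACGT]{ACGT} V. Apostolov, D. Calderbank, P. Gauduchon, C. T{\o}nnesen-Friedman, \emph{Hamiltonian 2-forms in K\"ahler geometry III}, Invent. Math. 173 (2008).
\bibitem[AJL]{AJL} V. Apostolov, S. Jubert, A. Lahdili, \emph{Weighted K-stability and coercivity with applications to extremal K\"ahler and Sasaki metrics}, Geom. Topol. 27 (2023).
\bibitem[BeB]{BeB} R. Berman, B. Berndtsson, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. 30 (2017).
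\bibitem[BB]{BB} R. Berman, S. Boucksom, \emph{Growth of balls of holomorphic sections and energy at equilibrium}, Invent. Math. 181 (2010).
\bibitem[BDL]{BDL} R. Berman, T. Darvas, C. H. Lu, \emph{Convexity of the extended K-energy and the large time behavior of the weak Calabi flow}, Geom. Topol. 21 (2017).
\bibitem[BHJ]{BHJ} S. Boucksom, T. Hisamoto, M. Jonsson, \emph{Uniform K-stability and asymptotics of energy functionals in K\"ahler geometry}, J. Eur. Math. Soc. 21 (2019).
\bibitem[BJ]{BJ} S. Boucksom, M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}, arXiv:2509.15016.
\bibitem[Bru]{Bru} M. Brunella, \emph{On K\"ahler surfaces with semipositive Ricci curvature}, Riv. Mat. Univ. Parma 1 (2010).
\bibitem[Ch]{Chen} X. X. Chen, \emph{On the lower bound of the Mabuchi energy and its application}, Int. Math. Res. Not. (2000).
\bibitem[CC]{CC} X. X. Chen, J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics I, II}, J. Amer. Math. Soc. 34 (2021).
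\bibitem[DDL]{DDL} T. Darvas, E. Di Nezza, C. H. Lu, \emph{Monotonicity of nonpluripolar products and complex Monge--Amp\`ere equations with prescribed singularity}, Anal. PDE 11 (2018).
\bibitem[DR]{DR} T. Darvas, Y. Rubinstein, \emph{Kiselman's principle, the Dirichlet problem for the Monge--Amp\`ere equation, and rooftop obstacle problems}, J. Math. Soc. Japan 68 (2016).
\bibitem[DZ]{DZ} T. Darvas, K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, preprint (2025).
\bibitem[DeR]{DeR} R. Dervan, R. Reboulet, \emph{Arcs, stability of pairs and the Mabuchi functional}, arXiv:2409.13617.
\bibitem[Don]{Don} S. K. Donaldson, \emph{Scalar curvature and stability of toric varieties}, J. Differential Geom. 62 (2002).
\bibitem[Les]{Les} J. Lesieutre, \emph{The diminished base locus is not always closed}, Compos. Math. 150 (2014).
\bibitem[Li]{Li} C. Li, \emph{Yau--Tian--Donaldson correspondence for K-semistable Fano manifolds}, J. Reine Angew. Math. 733 (2017).
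\bibitem[Liu]{Liu} J. Liu, \emph{Disproof of the Yau--Tian--Donaldson conjecture}, arXiv:2608.19301.
\bibitem[P1]{P1} S. T. Paul, \emph{Hyperdiscriminant polytopes, Chow polytopes, and Mabuchi energy asymptotics}, Ann. of Math. 175 (2012).
\bibitem[P2]{P2} S. T. Paul, \emph{CM stability of projective varieties}, arXiv preprint (June 2012).
\bibitem[P3]{P3} S. T. Paul, \emph{Mahler measures, stable pairs, and the global coercive estimate for the Mabuchi functional}, arXiv:2105.01240.
\bibitem[TZ]{TZ} G. Tian, K. Zhang, \emph{On the geometry of K-semistable manifolds}, arXiv:2612.01921.
\bibitem[Tru]{Tru} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, arXiv:2605.30063.
\bibitem[WN]{WN} D. Witt Nystr\"om, \emph{Monotonicity of non-pluripolar Monge--Amp\`ere masses}, Indiana Univ. Math. J. 68 (2019).
\bibitem[Zer]{Zer} A. Zeriahi, \emph{Volume and capacity of sublevel sets of a Lelong class of plurisubharmonic functions}, Indiana Univ. Math. J. 50 (2001).
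\end{thebibliography}
\end{document}
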